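\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{nota}[Theorem]{}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\codim}{codim}

\title{On the Kodaira dimension of period images}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the period image of a polarized integral variation of Hodge structure of rank $N$ dominates a variety of general type, with general fibre of dimension at most $CN$ for an absolute constant $C$. As a consequence, the largest dimension of a unirational subvariety of $A_g$ grows linearly with $g$.
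\end{abstract}

\maketitle

\section{Introduction}

By the work of Tai, Freitag and Mumford, the coarse moduli space $A_g$ of principally polarized abelian varieties is of general type for $g\geq 7$. A family of abelian varieties depending on free parameters is therefore special, and one would like to know how many moduli it can have. The same question has been asked for curves (see \cite[\S 1.1]{Fa}), and it makes sense for Hodge structures of any weight. For $A_g$, the classical result is the following.

\begin{Theorem}[Weissauer \cite{We}]
For $g\geq 13$, every subvariety of $A_g$ of codimension at most $g-13$ is of general type.
\end{Theorem}

The uniruled locus $A_1\times A_{g-1}$ shows that a statement of this form cannot be improved much. It leaves room for unirational subvarieties of dimension quadratic in $g$, and we know of no subquadratic bound in the literature. In higher weight, the bounds given by Griffiths transversality are quadratic as well (\cite{CKT}).

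We show that the true order of growth is linear, in every weight. A variety is said to be of general type if its smooth projective models are; we include the case of a point.

\begin{Theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $\mathbb V$ be a polarized $\Z$-variation of Hodge structure of rank $N$ on a smooth quasi-projective variety $S$, equivariant under a finite group $\Sigma$. Let $d$ be the generic rank of its period map. Then $S/\Sigma$ admits a dominant rational map to a variety of general type of dimension at least $d-CN$.

In particular, if $S/\Sigma$ is unirational or rationally connected, then $d\leq CN$.
\end{Theorem}

No assumption is made on the weight, on the monodromy group or on the degenerations, and no level structure is imposed. The group $\Sigma$, which need not act faithfully, allows us to treat coarse moduli spaces.

\begin{Theorem}\label{Ag}
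Let $Z$ be any subvariety of $A_g$.
\begin{enumerate}[(i)]
\item $Z$ dominates a variety of general type of dimension at least $\dim Z-2Cg$.
\item Either $\kappa(Z)=-\infty$ or $\kappa(Z)\geq \dim Z-2Cg$.
\item For $g\geq 8$, the largest dimension of a unirational subvariety of $A_g$ lies between $2g+5$ and $2Cg$.
\end{enumerate}
\end{Theorem}

The variety of general type in Theorem \ref{main} is itself a period image. Write the Lie algebra of the algebraic monodromy group as a sum $\g=\bigoplus\g_i$ of $\Q$-simple ideals. Suppose that $\g_{i,\C}$ has $f_i$ simple factors, and let $n_i$ be the least dimension of a non-trivial representation of one of them. For a set $I$ of indices put $N_I=\sum_{i\in I}f_in_i$. Since $\g_\C$ acts faithfully on $\C^N$, we have $N_I\leq N$. The period map splits as a product of maps $\Phi_i$ to domains $D_i$ (see \ref{period}), and we denote by $d(I)$ the generic rank of $\Phi_I=(\Phi_i)_{i\in I}$.

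\begin{Theorem}\label{criterion}
There is an absolute constant $C$ such that the following holds. Let $J$ be a set of indices with $d(I)\geq CN_I$ for all $I\subseteq J$. Then $D_J=\prod_{i\in J}D_i$ is Hermitian symmetric, and the closure $W_J$ of the image of $S$ in $\Gamma\backslash D_J$ is of general type. Here $\Gamma$ is the group of all automorphisms of $\g_J=\bigoplus_{i\in J}\g_i$ preserving $D_J$ and the lattice $\g_J\cap\mathrm{End}(\Z^N)$.
\end{Theorem}

The proof has four steps. In Section \ref{conormal} we deduce from the Ax--Schanuel theorem that the period map has no conormal vector of small rank. The Chow form of a determinantal variety then defines a non-zero tensor on $W_J$, whose poles we have to control. In Section \ref{weight} we study a Reid--Tai inequality for this tensor. It can fail, but only for rotations through tiny angles, in groups with mostly compact factors. In Section \ref{potential} we construct a plurisubharmonic function which compensates for these rotations and for the cusps, at a cost independent of the dimension. In Section \ref{cotangent} we conclude by a theorem of Campana and P\u aun.

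Theorem \ref{main} follows quickly from Theorem \ref{criterion}. The function $d(I)$ is the dimension of a sum of subspaces of a cotangent space, so $d(I)-CN_I$ is submodular. Hence there is a largest set $I_0$ on which it is minimal. Let $J$ be its complement. For $I\subseteq J$ we have
$$d(I)\geq d(I\cup I_0)-d(I_0)\geq CN_I,$$
so that $W_J$ is of general type. Comparing $I_0$ with the empty set gives $d(I_0)\leq CN$, whence $\dim W_J=d(J)\geq d-CN$. Finally, the lifts of elements of $\Sigma$ to the universal cover of $S$ permute the $\g_i$ and preserve the canonically defined set $J$. They act on $\g_J$ through $\Gamma$, so $S\to W_J$ factors through $S/\Sigma$. Theorem \ref{Ag} and two further consequences are proved in Section \ref{applications}.

Several of our tools have antecedents. Holomorphic tensors were used on subvarieties of $A_g$ by Freitag, Tsuyumine and Weissauer (see \cite{We}), and on other singular quotients in \cite{CRT}. The use of Galois conjugation to bound ages goes back to Tai \cite{Tai}. Brunebarbe \cite{Br} and Cadorel \cite{Ca} proved general type results for subvarieties in the presence of a level structure. Ax--Schanuel was applied to the rank of Betti maps in \cite{ACZ}, and to Hodge loci in \cite{BKU}. Khelifa \cite{Kh} bounded $d$ linearly in the Hodge numbers when the level is at least three and the Mumford--Tate domain is a period domain; Corollary \ref{hermitian} is related to his result. Section \ref{potential} is in the spirit of the estimates of \cite{HT} and \cite{BT2}. Its construction is a form of K\"ahler cutting (\cite{BGL}), and its commutation lemma is akin to the arithmetic Margulis lemma of \cite{FHR}.

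Varieties are complex and irreducible. We take $C=M+1$, where $M$ is a sufficiently large absolute integer, which we have not tried to evaluate. All other absolute constants are independent of $M$.

\section{Preliminaries}

\begin{nota}\emph{The period map.}\label{period}
By theorems of Deligne and Andr\'e (\cite{An}), $\g$ is semisimple and is an ideal of the Mumford--Tate algebra at every Hodge generic point. Each $\g_i$ carries a Hodge filtration $F$ of weight zero, which defines a map $\Phi_i:\widetilde S\to D_i$ on the universal cover. The domain $D_i$ is open in a flag variety $\check D_i$, whose cotangent space at $F$ is identified with $F^1\g_i$ by the Killing form. The map $\Phi=(\Phi_i)$ has generic rank $d$ (see \cite[Ch.~III]{GGK}). If a subvariety of $S$ contains a Hodge generic point, then its monodromy algebra is a sum of some of the $\g_i$, and the remaining $\Phi_i$ are constant along it.

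The algebra $\g_i$ is absolutely simple over a totally real field of degree $f_i$. We write $\g_{i,\C}=\bigoplus_\sigma\g_\sigma$, where $\sigma$ runs over the real places of this field, and we call $\sigma$ \emph{compact} if the corresponding real form is. If $F^2\g_i=0$, then $D_i$ is the product of the bounded symmetric domains $D_\sigma$ attached to the non-compact places.

We use the Ax--Schanuel theorem in the following form.
\end{nota}

\begin{Theorem}[{\cite[Thm.~1.1]{BT1}}]\label{AS}
Let $T\subseteq\prod\check D_i$ be an algebraic subvariety, and let $U\subseteq\Phi^{-1}(T)$ be an irreducible analytic germ whose image in $S$ is Zariski dense. Then $\codim U\geq\codim T$.
\end{Theorem}

\begin{nota}\emph{The classical domains.}\label{domains}
Let $V$ be the standard representation, of dimension $n$, of one of the groups below, and let $h$ be its invariant Hermitian form. A point of the domain $D$ is a subspace $E\subset V$ of dimension $k$, isotropic in types II--IV, on which $h$ is positive. We denote the cotangent space by $\p$.
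$$
\begin{array}{c|c|c|c|c}
\text{type}&\text{group}&\p&\rk D&\nu\\ \hline
\mathrm{I}&SU(k,n-k)&k\times(n-k)\text{ matrices}&\min(k,n-k)&n\\
\mathrm{II}&SO^*(2k)&\text{skew }k\times k&\lfloor k/2\rfloor&k-1\\
\mathrm{III}&Sp(2k,\R)&\text{symmetric }k\times k&k&k+1\\
\mathrm{IV}&SO(2,n-2),\ k=1&\C^{n-2}&2&n-2
\end{array}
$$
The line bundle $\lambda=\det E$ satisfies $K_{\check D}=\lambda^\nu$. For a local frame $e$ of $\lambda$, the function $\rho(e)=-\log\|e\|_h^2$ is strictly plurisubharmonic (psh), and it tends to $+\infty$ at the boundary of $D$.

The orbit closures of the complex stabilizer on $\p$ are cones $X(s)$, for $0\leq s\leq\rk D$. In types I--III, $X(s)$ consists of the matrices of rank at most $s$, or $2s$ in type II. We put $X(s)=\p$ for $s\geq\rk D$. The differences $\dim X(s)-\dim X(s-1)$ are positive, strictly decreasing and at most $n$ for $1\leq s\leq\rk D$.

A point $x=E$ defines a norm $\|\cdot\|_x$ on $V$, given by $h$ on $E$ and by $-h$ on $E^\perp$. We write $\dist$ for the Kobayashi distance; on a product it is the maximum over the factors. Up to absolute constants, the Kobayashi length of a tangent vector is its operator norm as a map $E\to E^\perp$. Consequently
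\begin{equation}\label{norm}
\log\|\gamma\|_x\leq C_0\dist(x,\gamma x)
\end{equation}
for $\gamma$ in the real group, with $C_0$ absolute. In type I we allow $\gamma\in U(k,n-k)$.
\end{nota}

\begin{nota}\emph{Two results on positivity.}\label{positivity}
Kiselman's minimum principle (\cite{Ki}) says the following. Let $\Omega\subseteq\C^a\times\C^b$ be pseudoconvex, invariant under real translations of $\C^b$, with connected fibres over $\C^a$. If $v(x,z)$ is psh on $\Omega$ and independent of $\mathrm{Re}\,z$, then $\inf_z v(x,z)$ is psh or identically $-\infty$.

Let $Y$ be smooth and projective. A line bundle on $Y$ is big if it has a singular metric with psh weights whose curvature dominates a K\"ahler form on some open set (\cite[Thm.~1.2]{Bou}). If a positive tensor power of $\Omega^1_Y$ contains a big invertible subsheaf, then $Y$ is of general type (\cite[Thm.~7.11]{CP}).
\end{nota}

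\section{The conormal bundle of the period map}\label{conormal}

The complex group of $\g$ acts on the cotangent bundle of $\prod\check D_i$, with moment map $(F,\xi)\mapsto\xi$. Let $\cO=\prod\cO_i$ be an orbit which is stable under scaling and is not the zero section. The image of $\cO_i$ is an adjoint orbit $O_i$, whose dimension we denote by $2o_i$.

\begin{Proposition}\label{orbit}
Suppose that on an open subset $U\subseteq\widetilde S$ there is a holomorphic map $x\mapsto(\Phi(x),\xi(x))\in\cO$ such that $\xi(x)$ annihilates the image of $d\Phi_x$. Then $d(I)<\sum_{i\in I}o_i$ for some set $I$.
\end{Proposition}

\begin{proof}
The symplectic form of the cotangent bundle restricts on $\cO$ to the pull-back of the Kirillov--Kostant form of $\prod O_i$. This has two consequences.

First, a fibre of $\cO_i\to\check D_i$ embeds isotropically in $O_i$, so it has dimension at most $o_i$. Therefore, for $\xi_i\in O_i$, the set $T_i=\{F:(F,\xi_i)\in\cO_i\}$ has codimension at least $o_i$ in $\check D_i$.

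Second, the Liouville form vanishes along $(x,c)\mapsto(\Phi(x),c\,\xi(x))$. So the map $U\times\C^*\to\prod O_i$ sending $(x,c)$ to $c\,\xi(x)$ has rank at most $\sum o_i$. Its fibres inject into $U$.

Choose a Hodge generic $x\in U$ at which every $\Phi_I$ has maximal rank. We obtain an irreducible germ $U'$ through $x$ with
$$\codim U'\leq\sum o_i-1,\qquad \Phi(U')\subseteq\prod T_i.$$
Let $S'$ be the Zariski closure of its image in $S$, and let $I$ be the set of those $i$ for which $\Phi_i$ is constant along $S'$. Then $\codim S'\geq d(I)$. The monodromy algebra of $S'$ is $\bigoplus_{i\notin I}\g_i$. By Theorem \ref{AS}, applied to the smooth locus of $S'$, the codimension of $U'$ in $S'$ is at least $\sum_{i\notin I}o_i$. Adding these two inequalities gives the claim.
\end{proof}

\begin{Corollary}\label{hermitian}
If $F^2\g_i\neq0$, then $d(\{i\})<n_i$.
\end{Corollary}

\begin{proof}
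The space $F^2\g_i$ contains a highest root vector $\xi$ of some $\g_\sigma$. The orbit of $(F,\xi)$ is a fibre bundle over the flag variety, and its points annihilate $d\Phi$ by Griffiths transversality. Proposition \ref{orbit} gives $d(\{i\})<o_i$. The minimal nilpotent orbit has $o_i=h^\vee-1$, where $h^\vee$ is the dual Coxeter number, and this is at most $n_i$ in every type.
\end{proof}

From now until the end of Section \ref{cotangent}, $J$ is a non-empty set as in Theorem \ref{criterion}, and $D=D_J$. By Corollary \ref{hermitian}, $D$ is Hermitian symmetric. Let $i\in J$. The list of irreducible domains shows that $\dim D_\sigma\leq n_i\rk D_\sigma$, so that $\sum_\sigma\rk D_\sigma\geq Mf_i$. Let $r=r_i$ be the least integer for which the numbers $r_\sigma=\min(r,\rk D_\sigma)$ have sum at least $Mf_i$. Then
\begin{equation}\label{ranks}
r\geq M,\qquad Mf_i\leq\sum_\sigma r_\sigma\leq(M+1)f_i.
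\end{equation}
We call $\sigma$ \emph{large} if $r_\sigma=r$. Large places exist, so $\g_i$ is classical and $n_i\geq2M$. Every place of type II or III is large, and places of type IV occur only together with places of type II.

Over all the non-compact places of all $i\in J$, form the cone
$$X=\prod_\sigma X_\sigma(r_\sigma)\subseteq\p=\bigoplus_\sigma\p_\sigma,\qquad p_\sigma=\dim X_\sigma(r_\sigma),\qquad p=\dim X.$$
It defines a $\Gamma$-invariant field of cones in the cotangent bundle of $\check D$.

Let $R(v_1,\dots,v_p)$ be the square of the Chow form of $\mathbb P X$. It is a polynomial in $p$ tangent vectors, of degree $\delta=2\deg X$ in each. It is invariant under unimodular linear substitutions among the $v_j$, and it vanishes exactly when they have a common zero on $\mathbb P X$.

Given linear coordinates on $\p$, call a set $B$ of $p$ coordinates a \emph{basis} if they are algebraically independent on $X$. The following fact is a form of the description of Chow polytopes in \cite{KSZ}.

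\begin{Lemma}\label{chow}
Give the coordinates real weights, and give the dual coordinates of each $v_j$ the same weights. Then every monomial of $R$ has weight at least $\delta\min_Bw(B)$, where $w(B)$ is the total weight of the basis $B$.
\end{Lemma}

\begin{proof}
By continuity and scaling we may take the weights to be generic integers. The part of $R$ of lowest weight is the Chow form of the limit of the cycle $2X$ under the corresponding one-parameter group. It is an eigenvector of the coordinate torus, so the limit is a sum of $\delta$ coordinate subspaces $\C^B$, and the lowest weight is the sum of the $w(B)$. Each such $B$ is a basis. Indeed, the initial form of a relation on $X$ among the coordinates in $B$ would vanish on $\C^B$.
\end{proof}

The complex stabilizer of a point acts on $R$ by a character. By Lemma \ref{chow}, $R$ is homogeneous of degree $\delta p_\sigma$ in the variables of the place $\sigma$. So $R$ spans a homogeneous line subbundle
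\begin{equation}\label{Lambda}
\Lambda=\bigotimes_\sigma\lambda_\sigma^{c_\sigma}\subseteq(\Omega^1_{\check D})^{\otimes p\delta},\qquad
c_\sigma=\frac{\delta\nu_\sigma p_\sigma}{\dim D_\sigma}\geq\frac{\delta\nu_\sigma r_\sigma}{\rk D_\sigma}\geq\delta(M-1).
\end{equation}
Here we used the concavity of $\dim X(s)$ and the inequalities $\nu_\sigma\geq\rk D_\sigma$ and $\nu_\sigma\geq M-1$. The group $\Gamma$ preserves $\Lambda$. It also preserves its homogeneous metric over $D$, because this metric is unique up to a scalar and a subgroup of finite index preserves it.

\begin{Proposition}\label{nonzero}
The pull-back of the tensor $R$ by $\Phi_J$ is not identically zero.
\end{Proposition}

\begin{proof}
Otherwise, at a general point the image of $d\Phi_J$, regarded as a linear system, has a base point on $\mathbb PX$. Since $X$ is a finite union of orbits, on some open set we find a conormal field $\xi$ with values in $X$, as in Proposition \ref{orbit}.

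Write $\g_{i,\C}=\p_i^-\oplus\mathfrak k_i\oplus\p_i$. The maps $\mathfrak k_i\to\p_i$ and $\p_i^-\to\mathfrak k_i$ given by $\mathrm{ad}\,\xi_i$ are transposes of each other up to sign. Hence
$$o_i=\dim[\mathfrak k_i,\xi_i]\leq\sum_\sigma p_\sigma\leq(M+1)f_in_i$$
for $i\in J$, by \eqref{ranks}, while $o_i=0$ for $i\notin J$. Proposition \ref{orbit} now contradicts the hypothesis on $J$.
\end{proof}

\section{The weight of an automorphism}\label{weight}

Let $\gamma$ be an automorphism of finite order of the $\Q$-algebra $\g_J$, which preserves $D$ and fixes a point $F\in\check D$. Write its eigenvalues on the tangent space at $F$ as $e^{2\pi iw}$ with $0\leq w<1$, and give the dual eigenspace in $\p$ the weight $w$. Define
$$\wt(\gamma)=\int_0^1\dim(T_qX\cap\p_{>x})\,dx\qquad(q\in X\text{ general}).$$
In any system of eigencoordinates, the greedy algorithm gives $\wt(\gamma)=\min_Bw(B)$. It follows that $\wt(\gamma^l)\leq l\wt(\gamma)$. The weight is the sum of the contributions of the cycles of places. If $X=\p$, it is the usual Reid--Tai sum.

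In this section we describe the automorphisms of weight less than $1$. Let $\langle a\rangle$ denote the distance from $a$ to $\Z$. If $\beta$ is an automorphism of finite order of $\g_\sigma$, let $\vartheta(\beta)$ be the maximum of $\langle a\rangle$ over its eigenvalues $e^{2\pi ia}$.

We first consider one place. In types I--III we view the matrix entries as the edges $jk$ of a graph. Its vertices are the rows and the columns in type I, and the indices in types II and III. A \emph{block} is an $r_\sigma\times r_\sigma$ submatrix, principal in types II and III.

\begin{Lemma}\label{edges}
Let $\mathcal E$ be either the set of edges crossing a partition of the vertices into two parts, or the set of edges with $\epsilon_j+\epsilon_k\neq0$ for given $\epsilon_j\in\{-1,0,1\}$. For every basis $B$ and every block, $|B\cap\mathcal E|$ is at least the number of edges of $\mathcal E$ in the block.
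\end{Lemma}

\begin{proof}
We have $|B\cap\mathcal E|\geq\dim(T_qX\cap\C^{\mathcal E})$. Write $q_{jk}=(t_j,t_k)$, where the $t_j$ are general vectors of a quadratic space of dimension $r_\sigma$, or of a symplectic space of dimension $2r_\sigma$ in type II. Deforming the $t_j$ linearly, we see that $T_qX$ contains the matrix with entries $(\epsilon_j+\epsilon_k)b(t_j,t_k)$, for every bilinear form $b$ with the symmetry of $q$. Its entries on the edges of $\mathcal E$ in a block can be prescribed arbitrarily.

In type I a partition is a special case of this. In types II and III, move the $t_j$ of one part by an infinitesimal isometry. The resulting tangent vector has entries $b(t_j,t_k)$ on the crossing edges and zero elsewhere, where $b$ is any form of the opposite symmetry. We conclude in the same way.
\end{proof}

In particular, a basis has at least $r_\sigma-1$ edges across every non-trivial partition.

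\begin{Lemma}\label{inner}
If $\beta$ is an inner automorphism of finite order of $\g_\sigma$ fixing $F$, then $\wt(\beta)\geq r_\sigma\vartheta(\beta)/16$.
\end{Lemma}

\begin{proof}
Let $\theta$ be the maximum of $\langle w\rangle$ over the weights of $\p_\sigma$. Since $\mathfrak k_\sigma=[\p_\sigma,\p_\sigma^-]$, we have $\vartheta(\beta)\leq2\theta$. If $r_\sigma\leq3$, then $X_\sigma(r_\sigma)=\p_\sigma$ and $\wt(\beta)\geq\theta$, which suffices.

Let $r_\sigma\geq4$. We show that $w(B)\geq(r_\sigma-2)\theta/4$ for every basis $B$. In suitable matrix coordinates we have $w_{jk}\equiv a_j+a_k$ modulo $\Z$. Put $x_j=\langle a_j\rangle$, so that $w_{jk}\geq|x_j-x_k|$. If $\max x_j-\min x_j\geq\theta/4$, we count the edges across the partitions $\{x_j\leq x\}\sqcup\{x_j>x\}$ and integrate in $x$. In type I we can always reach this case, by normalizing $a_j=0$ at one end of an edge realizing $\theta$.

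Otherwise write $a_j\equiv\epsilon_jx_j$ with $\epsilon_j=\pm1$. An edge realizing $\theta$ must join vertices of equal sign, and then every edge joining vertices of equal sign has weight at least $\theta/2$. By Lemma \ref{edges}, $B$ contains at least $r_\sigma-2$ such edges.
\end{proof}

If $\vartheta(\beta)<1/6$, the principal logarithm of $\beta$ is a derivation. It commutes with every automorphism that commutes with $\beta$.

\begin{Lemma}\label{places}
If $\wt(\gamma)<1$, then $\gamma$ preserves every $\g_\sigma$ and acts on it by an inner automorphism.
\end{Lemma}

\begin{proof}
As $\gamma$ is rational, it is enough to treat one large place $\sigma$ of each factor. Let $l$ be the length of its cycle, and let $\beta$ be the restriction of $\gamma^l$ to $\g_\sigma$. Then $l\wt(\beta)\leq\wt(\gamma^l)<l$. The automorphism $\beta^2$ is inner, so $\vartheta(\beta^2)\leq32/r$ by Lemma \ref{inner}.

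Suppose that $\beta$ is outer. Since it fixes $F$, we are in type I with square matrices, and $\iota=\beta\exp(-\frac12\log\beta^2)$ is an involution of the form $q\mapsto Aq^tA'$. The substitution $q\mapsto qA^t$ turns it into $q\mapsto\pm q^t$. At $q=TU^t$, with $T$ and $U$ having $r$ columns, the tangent space contains all the matrices $TbT^t$. Hence it meets the $(-1)$-eigenspace of $\iota$ in dimension at least $\binom r2$. The weights there are at least $1/4$, contradicting $\wt(\beta)<1$.

So $\beta$ is inner and $\vartheta(\beta)\leq16/r$. On the cycle of $\sigma$, the automorphism $\pi=\gamma\exp(-\frac1l\log\gamma^l)$ has order $l$, and it identifies the $l$ factors with each other. The weights of $\gamma$ are at least $1/(2l)$ on the kernel of the sum map $\p_\sigma^l\to\p_\sigma$. This kernel meets $T_qX$ in dimension at least
$$l\dim X_\sigma(r)-\dim X_\sigma(lr)\geq(l-1)r.$$
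Thus $(l-1)r<2l$, and $l=1$.
\end{proof}

\begin{Proposition}\label{small}
Assume that $\wt(\gamma)<1$ and that $\gamma$ is non-trivial on $\g_i$. Put $f=f_i$ and $\vartheta_\sigma=\vartheta(\gamma|\g_\sigma)$. Then $f$ exceeds a bound tending to infinity with $M$, and the following hold.
\begin{enumerate}[(i)]
\item At most $f^{0.6}$ places of $\g_i$ are non-compact.
\item The eigenvalues of $\gamma$ on $\g_i$ have order at most $f^{1.1}$, and $\vartheta_\sigma\leq f^{-0.9}$ at the large places.
\item At a place of type I--III, the weights are $w_{jk}=a_j+a_k$ with rational $a_j\geq0$ and $\sum a_j<2$. At a large place, $\sum a_j<1/2$. At a place of type IV, the weights are $a_0\pm a_j$ with rational $|a_j|\leq a_0<1/2$.
\end{enumerate}
\end{Proposition}

\begin{proof}
By the last two lemmas,
\begin{equation}\label{sum}
\sum_\sigma r_\sigma\vartheta_\sigma\leq16.
\end{equation}
Let $m>1$ be the order of an eigenvalue of $\gamma$ on $\g_i$. By rationality, all places have the same number of eigenvalues of order $m$. Let $\zeta$ be one of them at a large place $\sigma$, and put $\vartheta=\vartheta_\sigma\leq16/r$. There is a subgroup $H\subseteq(\Z/m)^*$ of index at most $f$ such that all the $\zeta^u$, for $u\in H$, are eigenvalues at $\sigma$.

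Consider the sums $G(a)=\sum_{u\in H}\zeta^{au}$, which are constant on $H$-orbits. For $1\leq a\leq1/(6\vartheta)$ we have $|G(a)|\geq|H|/2$. In this range, raising to the $a$-th power multiplies the arguments of the $\zeta^u$ by $a$, with no reduction modulo $2\pi$. So the orbits $aH\subseteq\Z/m$ are distinct, and each has $|H|$ elements. Parseval's identity $\sum_a|G(a)|^2=m|H|$ gives $|H|^2\leq48m\vartheta$. Therefore
\begin{equation}\label{order}
\varphi(m)^2\leq48f^2m\vartheta.
\end{equation}
Since $m\geq1/\vartheta\geq M/16$ and $\varphi(m)=m^{1-o(1)}$, it follows that $f$ is large, that $m\leq f^3$, and that $\omega=m/\varphi(m)$ is at most $f^{0.01}$.

All primitive $m$-th roots of unity have the same multiplicity on $\g_i$, and at most $2xm$ of them have $\langle a\rangle\leq x$. Hence at most $2\omega fx$ places $\sigma'$ have $\vartheta_{\sigma'}\leq x$. Taking $x=f^{-1/2}$ and using \eqref{sum}, we find at most $(2\omega+16)\sqrt f$ non-compact places, which proves (i). Taking $x=1/f$ and using \eqref{ranks} and \eqref{sum}, we find $2\omega r\geq(M-16)f$. Thus $r\geq f^{0.99}$, and (ii) follows from \eqref{sum} and \eqref{order}.

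We prove (iii) first at a large place. The principal logarithm gives rational numbers $a_j$ with $w_{jk}\equiv a_j+a_k$ and $|a_j+a_k|\leq\vartheta_\sigma$. Fix a basis $B$ with $w(B)<1$. It contains at most one edge with $a_j+a_k<0$, since such an edge has weight greater than $1/2$.

Suppose that the $a_j$ cannot be chosen non-negative. In types II and III some vertex is negative. At least $r-2$ of its neighbours in $B$ are then positive. In type I some edge has $a_j+a_k<0$. Shifting rows and columns in opposite directions, we make both of its ends negative, and we obtain $r-2$ positive rows and $r-2$ positive columns. In each case, Lemma \ref{edges} with $\epsilon_j=\mathrm{sign}(a_j)$ shows that $B$ has at least $\binom{r-2}2$ edges of non-zero weight. By (ii), $w(B)\geq\binom{r-2}2f^{-1.1}>1$, a contradiction. So we can take all $a_j\geq0$, and then $(r-1)\sum a_j\leq w(B)<1$.

At any other non-compact place $X_\sigma(r_\sigma)=\p_\sigma$, so the sum of all the weights is less than $1$. In type I, the congruences $w_{jk}+w_{j'k'}\equiv w_{jk'}+w_{j'k}$ are therefore equalities. Hence $w_{jk}=a_j+a_k$, and we obtain (iii) by normalizing the least column value to be zero. In type IV the weights come in pairs whose sums are congruent, hence equal. We take $2a_0$ to be their common value.
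\end{proof}

\section{The potential along the boundary}\label{potential}

By \cite{BB} and \cite{Bo}, the quotient $\Gamma\backslash D$ and the map from $S$ to it are algebraic. The set $\Phi_J(\widetilde S)$ is Zariski dense in $\check D$, being stable under monodromy. So its general point has trivial stabilizer in $\Gamma$. We can therefore choose a smooth projective model $Y$ of $W_J$ with an open subset $Y^\circ$, the complement of a divisor, which embeds in the locus over which $D\to\Gamma\backslash D$ is unramified.

Near a general point of a boundary component, take coordinates $(t,t')$ in which that component is $t=0$. Put $t=e^{2\pi iz}$ and $y=\mathrm{Im}\,z$. Let $\Phi(z,t')$ be a lift to $D$, with monodromy $\gamma\in\Gamma$. By the monodromy theorem and the nilpotent orbit theorem (\cite[(4.5), (4.9), (4.12)]{Sch}), we have $\gamma=\gamma_s\exp\eta$, with $\gamma_s$ of finite order and $\eta\in\g_J$ nilpotent and fixed by $\gamma_s$. Moreover,
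$$\Psi=\exp(-z\eta)\Phi$$
is holomorphic in $t'$ and in a root of $t$. Its value $F$ at the origin is fixed by $\gamma_s$, and $\exp(iy\eta)F\in D$ for large $y$.

For $i\in J$ we define a set $\cA_i$ of infinitesimal automorphisms of $D_i$, letting the boundary point and the lift vary.
\begin{itemize}
\item \emph{Nilpotent case.} If $\g_i$ has no compact place, $\cA_i$ consists of the non-zero components $\eta_i$.
\item \emph{Elliptic case.} If $\g_i$ has a compact place, then $\eta_i=0$ and $F_i\in D_i$. Suppose that $\wt(\gamma_s)<1$ and that $\gamma_s$ is non-trivial on $\g_i$. By Proposition \ref{small}(iii) there is an element $A$ vanishing at $F_i$ which acts by $2\pi iw$ on the tangent vectors of weight $w$. The set $\cA_i$ consists of these elements.
\end{itemize}
The collection $(\cA_i)$ is $\Gamma$-invariant. For $A\in\cA_i$, the automorphism $\exp A$ is induced by an element of $\Gamma$, and it determines $A$. In the elliptic case this is because $A$ vanishes on the whole fixed locus, with weights in $[0,1)$.

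In the elliptic case and in types I--III, we represent $A$ on $V_\sigma$ with eigenvalues $-2\pi ia_j$ on $E$ and $2\pi ia_k$ on $E^\perp$. In all types we twist the action of an elliptic $A$ on each $\lambda_\sigma$ by a scalar, so that it is trivial over the fixed locus. In both cases, put $\rho_i=\sum_\sigma\rho_\sigma$ and
$$\mu_A(x)=\frac{d}{dy}\Big|_{y=0}\rho_i(\exp(-iyA)e)=\sum_\sigma\mu_{A,\sigma}(x),$$
where $e=(e_\sigma)$ is a frame at $x$.

\begin{Lemma}\label{flow}
Let $A\in\cA_i$. Then $\exp(iyA)D_i\subseteq D_i$ for $y\geq0$, and $\mu_{A,\sigma}\geq0$. For an absolute constant $C_1$, the distance $\dist(x,\exp(A)x)$ is at most $C_1\mu_A(x)$ in the nilpotent case, and at most $C_1(\mu_A(x)+1)$ in the elliptic case.
\end{Lemma}

\begin{proof}
We work at one place, with the Hermitian form $P(v,v')=2h(iAv,v')$. Before twisting, $\mu_{A,\sigma}(x)$ is the trace of $P$ on $E$.

Let $A$ be nilpotent. In types I--III, the real space underlying $V$ carries a polarized nilpotent orbit of weight one, so $A^2=0$ and $P\geq0$ (\cite[\S6]{Sch}). In type IV we have $A^2=0$ by Galois conjugation from a place of type II. Hence $A=a\wedge b$, where $a$ and $b$ span a real isotropic plane, and $P(v,v)$ is a non-zero multiple of $\mathrm{Im}\big((v,a)\overline{(v,b)}\big)$. This has no zero on $D_\sigma$, so it is positive because $A$ defines a nilpotent orbit. In all types $\exp(iyA)$ changes $h|_E$ into $(h+yP)|_E$, which gives the first two assertions.

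Let $A$ be elliptic. In the bounded realization centred at a fixed point, $\exp(zA)$ is diagonal with entries $e^{2\pi izw}$, where $w\geq0$. The domain is convex, so the first assertion follows from the maximum principle. The function $y\mapsto\rho_\sigma(\exp(-iyA)e)$ is convex and bounded as $y\to-\infty$, which gives the second.

The orbit $s\mapsto\exp(sA)x$ has constant speed, so it remains to bound the length of $A$ at $x$. In types I--III we have $P\geq0$, and the difference of its traces on $E$ and on $E^\perp$ with respect to $\|\cdot\|_x$ does not depend on $x$. Its total trace is thus $2\mu_{A,\sigma}(x)$ in the nilpotent case. In the elliptic case it is at most $2\mu_{A,\sigma}(x)+8\pi$, by Proposition \ref{small}(iii). The total trace bounds $\|A\|_x$.

In type IV, let $v$ be a unit vector spanning $E$. Then $P(v,v)$ equals $\mu_{A,\sigma}(x)$ or $\mu_{A,\sigma}(x)+4\pi a_0$, so it is non-negative throughout the domain. Let $b$ be a real vector orthogonal to $v$ with $(b,b)=-1$. For $|z|<1$ the vector $v_z=v+\sqrt2zb+z^2\bar v$ defines a point of the domain, and
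$$0\leq P(v_z,v_z)=(1-|z|^2)\Big((1+|z|^2)P(v,v)+2\sqrt2\,\mathrm{Re}\big(\bar zP(v,b)\big)\Big).$$
Hence $|P(v,b)|\leq P(v,v)$ for all such $b$, which is the required bound.
\end{proof}

\begin{Lemma}\label{commute}
There are absolute constants $\alpha>0$ and $L>0$, with $L$ depending on the case, such that for $A,A'\in\cA_i$ and $x\in D_i$:
\begin{enumerate}[(i)]
\item if $\mu_A(x)\leq\alpha$, then $\exp A$ moves $x$ by less than $L$;
\item if $\exp A$ and $\exp A'$ both move $x$ by less than $2L$, then $[A,A']=0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In the nilpotent case choose $L$ with $e^{4C_0L}<2$, and then choose $\alpha<\min(1,L/C_1)$. In the elliptic case take $L=3C_1$. Then (i) follows from Lemma \ref{flow}.

For (ii), let $T=\exp A$ and $T'=\exp A'$ act on $V_\sigma$ at a large place $\sigma$. Any word in $T$ and $T'$ has a root of unity as determinant, and the corresponding automorphism preserves a lattice in $\g_i$. So its eigenvalues are algebraic integers. Every element of the ring $\overline\Z[T,T']$ therefore has integral trace. Applying this to its powers, we see that it has integral eigenvalues. Note also that an automorphism of $\C$ carries $V_\sigma$ to $V_{\sigma'}$ or its dual, where $\sigma'$ is the conjugate place, compatibly with the projective actions of $T$ and $T'$.

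\emph{Nilpotent case.} Since $A^2=0$, we have $\|1+A\|_x^2\geq1+\|A\|_x^2$. By \eqref{norm}, both $A$ and $A'$ have norm less than $1$ at every place. The eigenvalues of $AA'$ are algebraic integers all of whose conjugates have modulus less than $1$, so they vanish. At $\sigma$, positivity lets us write $iA=\sum h(\cdot,v_j)v_j$ and $iA'=\sum h(\cdot,v'_k)v'_k$. Then
$$\sum|h(v_j,v'_k)|^2=-\tr(AA')=0,$$
so $AA'=A'A=0$. By rationality, $[A,A']=0$ at all places.

\emph{Elliptic case.} We use Proposition \ref{small}. At $\sigma$, two distinct values $a_j$ (both of rows or both of columns, in type I) differ by an amount between $f^{-1.1}$ and $f^{-0.9}$. So $T$ has at most $f^{1/4}$ distinct eigenvalues. The ratio of two of them is a product of at most two eigenvalues on $\g_\sigma$, so its order $m$ lies between $f^{0.9}/2$ and $f^{2.2}$. The same holds for $T'$.

Let $Q=\prod_{\zeta'\neq\zeta}(T-\zeta')/(\zeta-\zeta')$ be an eigenprojector of $T$, and let $Q'$ be one of $T'$. Let $\Delta$ be the product of their denominators. Suppose that $[Q,Q']$ has an eigenvalue $b\neq0$. Then $\Delta b$ is an algebraic integer, so the mean of $\log|\Delta b|$ over its Galois conjugates is non-negative. We estimate this mean in three parts.
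\begin{itemize}
\item For $\zeta$ of order $m$, the mean of $\log|1-\zeta|$ is zero unless $m$ is a prime power, and it is always at most $2(\log m)/m$. So the mean of $\log|\Delta|$ is $O(f^{-1/2})$.
\item At a compact place the projectors are orthogonal. Their commutator has norm at most $1/2$, so $\log|b|\leq-\log2$.
\item At a non-compact place, \eqref{norm} and the formula for $Q$ give $\log|b|\leq O(f^{1/4}\log f)$. These places make up a proportion at most $f^{-0.4}$ of all places.
\end{itemize}
The mean is thus at most $-\log2+O(f^{-0.15}\log f)$. This is negative for $M$ large, a contradiction.

So $[Q,Q']$ is nilpotent. Its conjugate at a compact place is skew-Hermitian, hence zero. Therefore the eigenprojectors of $T$ and $T'$ commute at every place. No two eigenvalues of $A$ differ by a non-zero multiple of $2\pi i$, so $A$ is a linear combination of the eigenprojectors of $T$. The same holds for $A'$, and (ii) follows.
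\end{proof}

\begin{Proposition}\label{cut}
There are functions $u_i:D_i\to[-\infty,0]$, finite away from the fixed points of the $\exp A$ for $A\in\cA_i$, with the following properties.
\begin{enumerate}[(i)]
\item The function $\rho_i+u_i$ is psh, and $\sum_iu_i$ is $\Gamma$-invariant.
\item If $A\in\cA_i$ and $\exp A$ moves $x$ by less than $L$, then
$$\rho_i(e)+u_i(x)\leq\rho_i(\exp(-iyA)e)-\alpha y$$
for every $y\geq0$ such that $\exp(-iyA)x\in D_i$.
\end{enumerate}
\end{Proposition}

\begin{proof}
For a finite commuting subset $\mathcal B\subseteq\cA_i$, define $u_{\mathcal B}\leq0$ by
$$\rho_i(e)+u_{\mathcal B}(x)=\inf\Big\{\rho_i\Big(\exp\big(-i\textstyle\sum y_AA\big)e\Big)-\alpha\sum y_A\Big\}.$$
The infimum is over all $(y_A)\in\R_{\geq0}^{\mathcal B}$ such that $x'=\exp(-i\sum y_AA)x$ lies in $D_i$. By Lemma \ref{flow}, this condition persists when the $y_A$ decrease.

Put $y_A=\mathrm{Im}\,z_A>0$. The expression in braces is unchanged if $iy_A$ is replaced by $z_A$ in the exponential, so it is psh in $(x,z)$. It tends to $+\infty$ when $x'$ approaches the boundary of $D_i$. Hence, for $x$ in a ball, its domain is pseudoconvex, with connected fibres. By the minimum principle, $\rho_i+u_{\mathcal B}$ is psh.

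Suppose that no element of $\mathcal B$ vanishes at $x$. Since $D_i$ contains no entire curve, the $y_A$ are bounded, and the infimum is attained. At a minimum, $y_A>0$ implies $\mu_A(x')=\alpha$, so $\exp A$ moves $x'$ by less than $L$. Now $x$ is the image of $x'$ under a holomorphic self-map of $D_i$ commuting with $\exp A$. So $\exp A$ moves $x$ by less than $L$ as well.

Let $\mathcal B(x,L)$ be the set of $A\in\cA_i$ such that $\exp A$ moves $x$ by less than $L$. The sets $\mathcal B(x,2L)$ are finite by discreteness, and they are commuting by Lemma \ref{commute}. For $x$ near $x_0$ we have $\mathcal B(x,L)\subseteq\mathcal B(x_0,2L)$. By the previous paragraph, these two sets give the same infimum at $x$. This remains true if some $A$ vanishes at $x$, since both infima are then $-\infty$. Hence $u_i(x)=u_{\mathcal B(x,L)}(x)$ has the required properties.
\end{proof}

\section{The cotangent bundle of $W_J$}\label{cotangent}

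\begin{proof}[Proof of Theorem \ref{criterion}]
By Proposition \ref{nonzero}, the bundle $\Lambda$ of \eqref{Lambda} generates a subsheaf of rank one of $(\Omega^1_{Y^\circ})^{\otimes p\delta}$. We first examine it at a general boundary point, in the notation of Section \ref{potential}.

Choose a $\gamma_s$-stable grading $\g_{J,\C}=\p^-\oplus\mathfrak k\oplus\p$ splitting the filtration $F$. Write $\Psi=\exp(\omega)F$, with $\omega$ taking values in $\p^-$. Let $e^0$ be a frame at $F$, and use the frame $e=\exp(z\eta)\exp(\omega)e^0$ along $\Phi$. The corresponding generator of $\Lambda$ pulls back to the tensor
$$R_e(v_1,\dots,v_p)=R(\theta(v_1),\dots,\theta(v_p)),\qquad\theta(v)=v(\omega)+v(z)\,\eta_\Psi.$$
Here $\eta_\Psi$ is the value at $\Psi$ of the vector field $\eta$, read in the chart $\p^-$.

Let $v$ be $t\partial_t$ or one of the $\partial_{t'}$. Then $\theta(v)$ is holomorphic in a root of $t$, and $z\mapsto z+1$ transforms it by $\gamma_s$. So its coordinates of weight $w$ are $t^w$ times holomorphic functions. By Lemma \ref{chow}, $R_e$ is $O(|t|^{\delta\wt(\gamma_s)})$ on bounded combinations of these vector fields. Given $p$ arbitrary tangent vectors, a special unitary substitution ensures that only one of them involves $\partial_t$. Hence, in the ordinary coordinate frame,
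\begin{equation}\label{pole}
R_e=O\big(|t|^{\delta(\wt(\gamma_s)-1)}\big).
\end{equation}
The computation also shows that the line spanned by $R_e$ extends meromorphically in codimension one, hence over all of $Y$. Let $\mathcal L\subseteq(\Omega^1_Y)^{\otimes p\delta}$ be the resulting saturated subsheaf. It is reflexive of rank one, hence invertible.

Let $\ell$ be a local generator of $\mathcal L$, and write $R_e=\phi\,\ell$. Put $c=4\pi\delta/\alpha$. By \eqref{Lambda}, we have $c<c_\sigma$ for $M$ large. The functions
$$\psi=\log|\phi|^2+\sum_\sigma(c_\sigma-c)\rho_\sigma(e)+c\sum_i\big(\rho_i(e)+u_i\big)$$
depend neither on the frame nor on the lift. They are the weights of a singular metric on $\mathcal L|_{Y^\circ}$, whose curvature dominates a K\"ahler form by Proposition \ref{cut}. We claim that $\psi$ is bounded above near a general boundary point.

Fix a large $y_0$. Near the origin, $\exp(iy_0\eta)\Psi$ stays in a compact subset of $D$. By Lemma \ref{flow}, the functions $\rho_\sigma$ do not increase along the flow $\exp(iy\eta)$. So all the terms of $\psi$, except possibly the first, are bounded above. If $\gamma=1$, then $\Phi$ extends holomorphically and the first term is bounded above too. By \eqref{pole}, the same holds if $\wt(\gamma_s)\geq1$. Two cases remain.

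\begin{enumerate}
\item $\gamma_s=1$ and $\eta_i\neq0$ for some $i$. Then $A=\eta_i$ belongs to $\cA_i$.
\item $\wt(\gamma_s)<1$ and $\gamma_s$ is non-trivial on some $\g_i$. By Proposition \ref{small}(i), $\g_i$ has a compact place, so $\gamma$ acts on $D_i$ as $\exp A$ with $A\in\cA_i$ elliptic.
\end{enumerate}

In both cases, the points $\exp(-i(y-y_0)A)\Phi_i$ stay in a compact subset of $D_i$, and $\rho_i$ is bounded on the transported frames. We have just seen this in the first case. In the second, it holds because the coordinates of $\Phi_i$ of weight $w$ are $O(|t|^w)$. Moreover, $\exp A$ sends $\Phi_i(z,t')$ to $\Phi_i(z+1,t')$, and the distance between these points tends to zero as $y\to\infty$. Proposition \ref{cut}(ii) therefore gives
$$c(\rho_i(e)+u_i)\leq-c\alpha y+O(1)=\delta\log|t|^2+O(1).$$
By \eqref{pole} we have $\log|\phi|^2\leq-\delta\log|t|^2+O(1)$, and the claim follows.

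The weights $\psi$ thus extend as psh functions in codimension one, hence over all of $Y$. By \ref{positivity}, $\mathcal L$ is big and $Y$ is of general type.
\end{proof}

\section{Subvarieties of $A_g$}\label{applications}

\begin{proof}[Proof of Theorem \ref{Ag}]
Take a component of the preimage of $Z$ in the moduli space with full level $3$ structure. Let $S$ be its smooth locus and $\Sigma$ its stabilizer in $Sp_{2g}(\Z/3)$. Then $S/\Sigma$ is birational to $Z$. The universal family gives a $\Sigma$-equivariant variation with $N=2g$ and $d=\dim Z$, so (i) follows from Theorem \ref{main}.

For (ii), pass to smooth models and to the Stein factorization of the map in (i). The base $W$ is still of general type. If $\kappa(Z)\geq0$, the general fibre has non-negative Kodaira dimension. The additivity of the Kodaira dimension over a base of general type (\cite{Vi}) then gives $\kappa(Z)\geq\dim W$.

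A unirational variety dominates no variety of general type of positive dimension, which gives the upper bound in (iii). The lower bound is given by the Jacobians of pentagonal curves, which form a unirational family of dimension $2g+5$ (\cite{AC}).
\end{proof}

When the monodromy algebra has a single factor, there is no need to pass to a quotient.

\begin{Corollary}
In the setting of Theorem \ref{main}, assume that $\g$ is $\Q$-simple and that $d=\dim S\geq CN$. Then $S/\Sigma$ is of general type.
\end{Corollary}

\begin{proof}
Theorem \ref{criterion} applies to the unique factor, and $S/\Sigma\to W_J$ is generically finite.
\end{proof}

We close with an arithmetic consequence. The Bombieri--Lang conjecture predicts that, over a finitely generated field of characteristic zero, the rational points of a positive-dimensional variety of general type are not Zariski dense.

\begin{Corollary}
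If the Bombieri--Lang conjecture holds, then for every number field $K$ the Zariski closure of $A_g(K)$ has dimension at most $2Cg$.
\end{Corollary}

\begin{proof}
Let $Z$ be a component of this closure. The map of Theorem \ref{Ag}(i) is defined over a finitely generated extension of $K$, over which its target has dense rational points. The target is therefore a point.
\end{proof}

\end{document}
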